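\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ques}[theo]{Question}
\newtheorem{rema}[theo]{Remark}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\U}{\mathcal U}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\onto}{\twoheadrightarrow}
\newcommand{\oas}{$\omega$-as}

\title{Virtual lifting of equations in Burnside groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a non-elementary, torsion-free, hyperbolic group and $G$ an arbitrary finitely generated group.
We prove that $G$ has a finite index subgroup on which every morphism $G\to\Gamma/\Gamma^n$ lifts to $\Gamma$, for all large odd $n$.
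On the whole of $G$, the morphism lifts once a bounded number of roots is adjoined to $\Gamma$.
We also prove that the periodic quotients of $\Gamma$ are asymptotically equationally noetherian, which was left open by Coulon and Sela.
As an application, the existential theories of the groups $\Gamma/\Gamma^p$, for $p$ prime, converge to that of the $\Q$-completion of $\Gamma$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Gamma$ be a group and $n$ a positive integer.
We write $\Gamma^n$ for the subgroup generated by all $n$-th powers, and $\pi\colon\Gamma\onto\Gamma/\Gamma^n$ for the projection onto the \emph{periodic quotient}.
When $\Gamma$ is free, this quotient is a free Burnside group.
Throughout the article $\Gamma$ is a non-elementary, torsion-free, hyperbolic group, so that $\Gamma/\Gamma^n$ is infinite for large odd $n$ \cite{NA,Ol,DG}.

A system of equations without coefficients, in finitely many unknowns, is a presentation of a finitely generated group $G$.
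Its solutions in a group are the morphisms from $G$ to that group.
A morphism $\phi\colon G\to\Gamma/\Gamma^n$ \emph{lifts} if $\phi=\pi\circ\tilde\phi$ for some $\tilde\phi\colon G\to\Gamma$.
Coulon and Sela \cite{CS} raised the following problem.

\begin{ques}\label{q:main}
Given $G$, does every morphism $G\to\Gamma/\Gamma^n$ lift when $n$ is odd and large enough?
\end{ques}

They point out two obstructions.
The group $\Z/3\Z$ embeds in $\Gamma/\Gamma^n$ when $3$ divides $n$.
The equation $x^2y^2=z^2$ has non-commuting solutions in Burnside groups of odd exponent, where square roots exist, but none in a free group.
The second example comes from a \emph{root splitting}: a non-trivial amalgam $A*_CB$ in which $B$ is abelian and $C$ has finite index in $B$.
This index is the \emph{order} of the splitting, and we call $A$ its \emph{floor}.

The main theorem of \cite{CS} says that morphisms with non-abelian image lift, provided that no quotient of $G$ has an essential root splitting.
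(The inessential ones are those in which $C$ is a free factor of $A$ isomorphic to $B$.)
This hypothesis fails as soon as $G$ maps onto a non-abelian free group.
We show that, up to finite index, Question~\ref{q:main} has a positive answer with no hypothesis on $G$ or on the morphism.

\begin{theo}[see Corollary~\ref{c:virtual}]\label{i:virtual}
Every finitely generated group $G$ has a finite index subgroup $G_0$ with the following property.
There is $N$ such that for every odd $n\geq N$ and every morphism $\phi\colon G\to\Gamma/\Gamma^n$, the restriction of $\phi$ to $G_0$ lifts to $\Gamma$.
\end{theo}

\begin{rema}
Both the index and $N$ must depend on $G$, as $G=\Z/q\Z$ and $G=\Gamma/\Gamma^m$ show.
The statement is false for even exponents.
Indeed, let $\Gamma$ be free and $n$ a large power of $2$.
By Ivanov and Ol'shanski\u\i\ \cite{IO}, the centralizer of any finite $2$-subgroup of $\Gamma/\Gamma^n$ contains a free Burnside group of exponent $n$ and infinite rank.
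Hence there is a morphism from $\Z\times F_2$ to $\Gamma/\Gamma^n$ which maps $\Z$ onto a group of order $n$ and $F_2$ onto an infinite group.
Centralizers in $\Gamma$ are cyclic, so for large $n$ it does not lift on a fixed finite index subgroup.
\end{rema}

\paragraph{Root towers.}
Theorem~\ref{i:virtual} follows from a description of the morphisms on the whole of $G$.
In this article a group is \emph{CSA} if its maximal abelian subgroups are malnormal and it has no element of order two.

\begin{defi}
A \emph{root tower over $\Gamma$} is the last term $P$ of a chain of CSA groups $\Gamma=P_0\subset\dots\subset P_h=P$, where each $P_{i+1}=P_i*_{C_i}B_i$ is a root splitting and $C_i$ is maximal abelian in $P_i$.
The groups $B_i$ may have odd torsion.
The \emph{size} of $P$ is the product of the orders.

A morphism $\phi\colon G\to\Gamma/\Gamma^n$ is \emph{$s$-liftable} if it factors as $G\to P\to\Gamma/\Gamma^n$, where $P$ has size at most $s$, and the second map $\hat\pi$ extends $\pi$ and satisfies $\hat\pi(B_i)=\hat\pi(C_i)$ for all $i$.
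\end{defi}

\begin{theo}[see Theorem~\ref{t:main}]\label{i:tower}
For every finitely generated group $G$ there are $s$ and $N$ such that, for every odd $n\geq N$, every morphism $G\to\Gamma/\Gamma^n$ is $s$-liftable.
\end{theo}

\paragraph{Equational noetherianity.}
The next property is called \emph{asymptotic equational noetherianity} in \cite{CS}.
It is proved there when no quotient of $G$ has an essential root splitting, and the general case is left open.

\begin{theo}[see Theorem~\ref{t:main}]\label{i:noeth}
Let $F$ be a finitely generated free group and $G=F/R$ any quotient.
There are a finite set $W\subset R$ and an integer $N$ such that, for every odd $n\geq N$, every morphism $F\to\Gamma/\Gamma^n$ killing $W$ factors through $G$.
\end{theo}

\paragraph{Groups with unique roots.}
For a subring $D$ of $\Q$, let $\Gamma^D$ be the $D$-completion of $\Gamma$, obtained by freely adjoining unique $p$-th roots for all primes $p$ invertible in $D$ \cite{Ba,MR}.
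When $\Gamma$ is free, $\Gamma^\Q$ is a free $\Q$-group.
Kharlampovich and Myasnikov \cite{KM2} proved that the solvability of finite systems of equations in such a group is decidable.

\begin{theo}[see Corollary~\ref{c:roots}]
The group $\Gamma^\Q$ is equationally noetherian for systems without coefficients.
An existential sentence in the language of groups holds in $\Gamma^\Q$ if and only if it holds in $\Gamma/\Gamma^p$ for all large primes $p$, and if and only if it does so for infinitely many primes.
\end{theo}

Our proofs use ultrafilters and give no effective value for $s$ or $N$.

\paragraph{Strategy.}
From \cite{CS} we take the approximation of $\Gamma/\Gamma^n$ by groups acting on uniformly hyperbolic spaces, and the structure of the resulting limit trees.
The shortening argument of \cite{CS} stops when the limit tree is dual to root splittings.
One would like to pass to the floor and start again.
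However the floor is a subgroup and not a quotient, so the usual descending chain arguments do not show that this process terminates.

For a finitely presented group we replace them by an induction on the complexity of a presentation.
We use triangular complexes with abelian vertex stabilizers, and resolve splittings as Dunwoody \cite{Du} and Delzant--Potyagailo \cite{DP} do.
The complexity counts triangles, and then short cycles in links.
The second count is a numerical form of an idea of Louder and Touikan \cite{LT}, who follow cones and stable pairs of triangles down a hierarchy.
A complex of minimal complexity consists of surfaces and of pieces which are elliptic in every abelian splitting.
A version of the shortening argument of Rips and Sela \cite{RS} then proves Theorem~\ref{i:tower} for finitely presented groups.

The general case follows once the family of all root towers is known to be equationally noetherian.
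As in Sela's work \cite{Se09}, we consider a minimal counterexample.
We show that it has an infinite sequence of floors.
Since it need not be finitely presented, the accessibility theorem of \cite{LT} does not apply.
We prove a substitute for finitely generated groups, modelled on Scott's argument \cite{Sc}, with a relative $\ell^2$-Betti number in place of the number of free factors.
One step is a relative form of Weidmann's theorem that adjoining a root does not decrease the rank \cite{We}; see also Louder \cite{Lo}.

\paragraph{Outline of the article.}
Section~\ref{s:prelim} collects background.
Sections~\ref{s:complex} and~\ref{s:short} treat triangular complexes and the shortening argument.
Section~\ref{s:lift} proves the lifting theorem for finitely presented groups.
Section~\ref{s:access} contains the accessibility theorem, which we apply to root towers in Section~\ref{s:towers}.
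The statements above are deduced in Section~\ref{s:appl}.

\section{Preliminaries}\label{s:prelim}

We fix a non-principal ultrafilter $\omega$ and write \oas\ for ``for $\omega$-almost every $k$''.
The \emph{limit group} of a sequence of morphisms $G\to H_k$ is the image of $G$ in the ultraproduct $\prod_\omega H_k$.
An \emph{abelian splitting} is an action on a simplicial tree with abelian, possibly trivial, edge stabilizers.

\subsection{Root splittings}

The class of CSA groups is closed under subgroups and ultraproducts.
In a CSA group, commutation is transitive on non-trivial elements and virtually solvable subgroups are abelian.
If $A$ is CSA, $C$ is maximal abelian in $A$, and $B\supset C$ is abelian without involutions, then $A*_CB$ is CSA \cite{MR}.

Conversely, let $L=A*_CB$ be a non-trivial amalgam with $L$ CSA, $B$ abelian and $C\neq1$.
Then $B$ is maximal abelian in $L$, and $C$ is maximal abelian in $A$.
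A non-trivial elliptic element fixes either one vertex of the Bass--Serre tree or the star of a vertex of type $B$.
Thus the action is $2$-acylindrical, and non-elliptic abelian subgroups are infinite cyclic.

\begin{lemm}\label{l:liftable}
Let $n$ be odd and $\phi\colon G\to\Gamma/\Gamma^n$ a morphism.
\begin{enumerate}
\item Suppose that $G$ is the pushout of $G_0\leftarrow C\subset B$, with $B$ finitely generated abelian and $\phi(B)=\phi(C)$.
Let $q$ be the order of the torsion subgroup of $B/C$.
If $\phi$ is $s$-liftable on $G_0$, then it is $sq$-liftable.
\item If $G=G_1*G_2$ and $\phi$ is $s_i$-liftable on $G_i$, then it is $s_1s_2$-liftable.
\item If $G$ is finitely generated abelian and $\phi(G)$ is cyclic, then $\phi$ is $s$-liftable for some $s$ depending only on $G$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Write $B=B'\oplus\Z^r$ with $[B':C]=q$.
Let $\tilde\phi\colon G_0\to P$ be a lift, and $Z$ a maximal abelian subgroup of $P$ containing $\tilde\phi(C)$.
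Let $Z'$ be the abelian pushout of $Z\leftarrow C\subset B'$, divided by its $2$-primary torsion.
Then $Z$ embeds in $Z'$ with index at most $q$, and $\hat\pi$ extends to $P*_ZZ'$ with $\hat\pi(Z')=\hat\pi(Z)$.
Map $B'$ to $Z'$, and each basis vector of $\Z^r$ to an element of $\tilde\phi(C)$ with the correct projection.

(2) Start from the inclusion of $\Gamma$ in the first tower.
Apply the previous construction to the successive stages of the second one.

(3) Map $\Z$ onto $\phi(G)$ and apply (1) to $\Z\subset\Z\times G$.
\end{proof}

\begin{lemm}\label{l:virtual}
An $s$-liftable morphism lifts to $\Gamma$ on a subgroup of index at most $s$.
\end{lemm}

\begin{proof}
The kernel $K$ of $P_{i+1}\onto B_i/C_i$ is the amalgam along $C_i$ of the groups $bP_ib^{-1}$, where $b$ runs over coset representatives.
Choose $c_b\in C_i$ with $\hat\pi(c_b)=\hat\pi(b)$.
The formula $bgb^{-1}\mapsto c_bgc_b^{-1}$ defines a morphism $K\to P_i$ commuting with $\hat\pi$.
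We conclude by taking preimages, one stage at a time.
\end{proof}

\subsection{Approximation of periodic groups}\label{s:approx}

The following is proved in \cite[Section~3 and Appendix~A]{CS}.
There are $\delta>0$ and a function $\rho=\rho(n)$ tending to infinity such that, for large odd $n$, the group $\Gamma/\Gamma^n$ is the direct limit of CSA groups $\Gamma=\Gamma_0\onto\Gamma_1\onto\cdots$.
We call them its \emph{approximation groups}.
Finite subgroups of $\Gamma/\Gamma^n$ are cyclic.
Each $\Gamma_j$ acts on a $\delta$-hyperbolic length space $M$ with an invariant set of cone points, and this action belongs to the class $\mathfrak H_\delta(\rho)$ of \cite{CS}.

Let $M^+$ be the complement of the open $\rho$-balls around the cone points.
For a finite set $U$ of isometries, the \emph{energy} is
\[
\lambda(U)=\inf_{x\in M}\max_{u\in U}|ux-x|.
\]
We define $\lambda^+(U)$ in the same way with $x\in M^+$.
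The energy $\lambda(\psi)$ of a morphism is that of the image of a fixed generating set.
We use the following properties.

\begin{itemize}
\item[(A1)] A non-trivial $g\in\Gamma_j$ is of one of three types, and commuting non-trivial elements have the same type.
Suppose that $|gx-x|\leq d$.
\begin{itemize}
\item If $g$ is \emph{elusive}, then $x$ is within $d/2+\delta$ of a point depending only on $g$.
\item If $g$ is \emph{loxodromic}, then $x$ is within $d/2+O(\delta)$ of its axis. The centralizer of $g$ is infinite cyclic.
\item If $g$ is \emph{conical}, it fixes a unique cone point $c$, and $|x-c|\leq\rho+d/2+\delta$.
Its centralizer is the stabilizer of $c$, a finite cyclic group.
Up to an error $\delta$, distances in the punctured $\rho$-ball around $c$ obey the hyperbolic law of cosines, for an angle function on which this stabilizer acts faithfully by rotations.
\end{itemize}
\item[(A2)] If $U$ generates a non-abelian group, then $\lambda^+(U)\leq2|U|\lambda(U)$.
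\item[(A3)] Let $G$ have a finite presentation with relators of length at most $\ell$, and let $j\geq1$.
A morphism $\psi\colon G\to\Gamma_j$ with non-abelian image and $\lambda(\psi)<\rho/100\ell$ lifts to $\Gamma_{j-1}$.
\end{itemize}

\subsection{Limit trees}\label{s:trees}

We consider sequences of CSA groups $H_k$ acting on spaces $M_k$, in two situations.
\begin{itemize}
\item[(I)] $H_k$ is an approximation group of $\Gamma/\Gamma^{n_k}$, where $n_k$ is odd and tends to infinity.
\item[(II)] $M_k$ is the Bass--Serre tree of a root splitting of $H_k$ with non-trivial edge group. Here we set $M_k^+=M_k$.
\end{itemize}
In case (II), properties (A1) and (A2) also hold, with every elliptic element counted as elusive.

\begin{prop}\label{p:limit}
Let $G$ be finitely generated and let $\psi_k\colon G\to H_k$ be morphisms whose energies tend to infinity.
Assume that the limit group $L$ is non-abelian and freely indecomposable.
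Let $Y$ be the $\R$-tree obtained as the ultralimit of the spaces $M_k/\lambda(\psi_k)$, based at almost minimizing points.
Then a subgroup of $L$ which is elliptic in all abelian splittings of $L$ fixes a point of $Y$.
\end{prop}

\begin{proof}
In case (I), arc stabilizers are abelian and the minimal subtree of $Y$ is a graph of actions with abelian edge groups \cite[Sections~7.3 and~7.4]{CS}.
Each vertex action is of one of four kinds:
peripheral, and then the vertex group fixes a point;
simplicial;
axial, with abelian vertex group;
or dual to an arational foliation on an orbifold, with trivial kernel.
In case (II), acylindricity gives a super-stable action with abelian arc stabilizers and trivial tripod stabilizers.
The same description then holds, without peripheral vertices, by \cite{Se97} and \cite[Theorem~5.1]{Gu}.

Let $H$ be elliptic in all abelian splittings.
It lies in a vertex group $L_v$.
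If $v$ is simplicial, we refine the splitting by the vertex tree, and $H$ fixes a point of it.
If $v$ is axial, let $K$ be the kernel of the action of $L_v$ on its line.
It contains the incident edge groups, and $L_v/K$ is free abelian.
Every morphism $L_v/K\to\Z$ gives an abelian splitting of $L$, hence $H\subset K$.
If $v$ is an orbifold vertex, then $H$ is elliptic in the splittings dual to all simple closed geodesics.
So $H$ is finite or lies in a boundary subgroup \cite[Section~5]{GL}, and it fixes a point.
\end{proof}

\section{Triangular complexes}\label{s:complex}

In this section $L$ is a finitely generated CSA group.

\subsection{Reduced complexes}

An \emph{$L$-complex} is a connected $2$-complex $X$ with triangular $2$-cells, on which $L$ acts cocompactly with abelian vertex stabilizers $Z_v$.
The lifts of the elements of $L$ to the universal cover $\tilde X$ form an extension $G(X)$ of $L$ by $\pi_1X$.
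We always assume that $G(X)$ is finitely generated.
We say that $X$ \emph{dominates} $X'$ if there is an epimorphism $G(X)\onto G(X')$ commuting with the projections onto $L$.
An edge is \emph{free} if it lies in no triangle.

The complex is \emph{reduced} if the stabilizers of the two ends of an edge never commute, and no two triangles have the same sides.
Then $L$ acts freely on edges, since an element swapping the ends of an edge would have a non-trivial square fixing both.
The stabilizer of a triangle is trivial or has order three.
In the second case the triangle is \emph{symmetric}.

\paragraph{Reduction.}
Let $e$ be an edge whose ends have commuting stabilizers.
The stabilizer of the component of $Le$ containing $e$ is generated by these two groups and, if the ends are in the same orbit, by an element carrying one end to the other.
It is abelian because $L$ is CSA.
We may therefore collapse the orbit of $e$, identify the sides of the resulting bigons, and discard the degenerate triangles.
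Repeating this, and then identifying triangles with the same sides, gives a reduced complex dominated by $X$.
If no triangle degenerates, only free edges have been collapsed.

\paragraph{Presentations.}
A \emph{triangular presentation} of a group $G$ is a finite graph of groups with abelian vertex groups and trivial edge groups, together with finitely many relators which are loops of length three.
A finitely presented group has one in which any given finite set of elements is conjugate into vertex groups.

An epimorphism $G\onto L$ develops such a presentation into an $L$-complex, with one free orbit of triangles for each relator.
After reduction we get a complex $X$ and an epimorphism $G\onto G(X)$ over $L$.
Conversely, a reduced complex gives a triangular presentation of $G(X)$.
The quotient of $Z_v$ by the elements occurring in the relators is then a quotient of $G(X)$.
Hence $Z_v$ is finitely generated and $G(X)$ is finitely presented.

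\paragraph{Links and pieces.}
Let $X$ be reduced.
The link of $v$ is the graph with a vertex for each edge at $v$ and an edge for each corner at $v$.
By a \emph{link component} we mean a component $\Lambda$ containing at least one corner.
Its stabilizer $Z_\Lambda\subset Z_v$ acts on it freely and cocompactly.

A \emph{piece} is a class of triangles for the equivalence relation generated by sharing an edge.
The \emph{incidence graph} of $X$ has a node for each vertex, piece and free edge.
It has an edge for each link component and each end of a free edge.
The incidence graph of $\tilde X$ is a $G(X)$-tree, which we call the \emph{incidence tree}.

\paragraph{Complexity.}
A \emph{flag} is a triangle with an oriented side.
A \emph{hinge} is a pair of distinct flags with the same oriented side, that is, a path of length two in a link.
A \emph{cycle} is an embedded circle in a link.
Let $T$ and $F$ be the numbers of orbits of triangles and of flags.
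Let $N_\ell$ be the number of orbits of hinges lying on a cycle of length at most $\ell$.
The \emph{complexity} of $X$ is
\[
c(X)=(T,F,-N_1,-N_2,\dots),
\]
ordered lexicographically.
The sequence $(N_\ell)$ is non-decreasing and bounded by $F^2$.
It is therefore encoded by the $F^2$ times, possibly infinite, at which it first reaches $1,\dots,F^2$.
It follows that complexities are well ordered.

\subsection{Resolving a splitting}

The construction below is that of \cite{DP,LT}, except that the different link components at a vertex stay attached to each other.
Let $X$ be reduced.
Let $S$ be a $G(X)$-tree whose edge stabilizers have abelian image in $L$, for instance an abelian splitting of $L$.
All choices are made equivariantly.

A vertex $v$ of $\tilde X$ is \emph{moving} if one of its groups $Z_\Lambda$ is not elliptic.
Then $Z_v$ translates along an axis $\ell_v$.
We choose an end of this axis, and call it $\xi_\Lambda$ for every $\Lambda$ at $v$.
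If $v$ is not moving, we attach for each $\Lambda$ a new leaf $\xi_\Lambda$ at a vertex of $S$ fixed by $Z_\Lambda$.
Ends of free edges are treated as link components with trivial stabilizer.

The stabilizer of an end of $S$ has metabelian, hence abelian, image in $L$.
So the two ends of an edge $e$ receive distinct points, which span a segment, ray or line $\ell_e$.
A triangle spans a tripod, with three legs and a \emph{centre} in $S$.

Replace each $\ell_e$ and each $\ell_v$ by a separate path.
Its vertices, called \emph{crossings}, are the edges of the line.
Its edges, called \emph{turns}, are the pairs of consecutive edges of the line.
We glue these paths as follows.
\begin{itemize}
\item For each triangle, glue its sides along their common legs, and attach a triangle to the three turns at the centre.
\item For each moving vertex $v$ and each edge $e$ at $v$, glue $\ell_e$ to $\ell_v$ along a common subray.
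We take these subrays far out, beyond the centres of the triangles containing $e$.
\item For each other vertex $v$, identify the crossings over its leaves to one vertex, still called $v$.
\end{itemize}
We get a cocompact $G(X)$-complex whose vertex stabilizers have abelian image in $L$.

This complex is simply connected.
Indeed, the construction applied to a single closed cell of $\tilde X$ gives a contractible complex.
The homotopy colimit of these complexes is homotopy equivalent to $\tilde X$, and it maps onto their colimit with connected fibres.
We divide by $\pi_1X$, reduce, and call the result $X_S$.
It is dominated by $X$, and elements which fix a non-moving vertex still fix a vertex.

\begin{lemm}\label{l:resolve}
We have $c(X_S)\leq c(X)$.
If equality holds, the triangles of $X$ and $X_S$ correspond bijectively, and:
\begin{enumerate}
\item the triangles along any cycle of $\tilde X$ have the same centre;
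\item every hinge on a cycle of $X_S$ is a hinge of $X$;
\item the stabilizers of the pieces of $X_S$ are elliptic, if $S$ is a splitting of $L$.
\end{enumerate}
\end{lemm}

\begin{proof}
Every triangle of $X_S$ comes from a triangle of $X$.
We may assume that neither $T$ nor $F$ drops, so that triangles and flags correspond bijectively.
Adjacent triangles of $X_S$ share a turn, hence a centre, which gives (3).

Let $\kappa$ be a cycle in a link component $\Lambda$, lifted to $\tilde X$.
The lines of its edges start from $\xi_\Lambda$ and stay together until the first centre $x$ of a triangle of $\kappa$.
Between two consecutive triangles of $\kappa$ centred at $x$, all the turns at $x$ are identified.
So the corners of the triangles centred at $x$ form a closed path in a link of $X_S$, with no repeated corner.

Call $\kappa$ \emph{good} if all its triangles are centred at $x$ and this path is embedded.
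If $\kappa$ is not good, the path contains a cycle made of a proper subset of the corners of $\kappa$.
One of its hinges is not a hinge of $X$, because no proper subset of these corners closes up in $X$.

Suppose that some cycle is not good, and let $\ell$ be the least length of such a cycle.
Then $N_m(X_S)\geq N_m(X)$ for all $m<\ell$, strictly for $m=\ell-1$.
Thus $c(X_S)<c(X)$.
If all cycles are good, then (1) holds and $N_m(X_S)\geq N_m(X)$ for all $m$.
Equality for all $m$ gives (2).
\end{proof}

\subsection{Taut complexes}

We sometimes distinguish finitely many conjugacy classes of elements of $G(X)$ which fix vertices of $\tilde X$.
These elements are called \emph{pinned}.
A reduced complex $X$ is \emph{taut} if it dominates no reduced complex of smaller complexity in which the pinned elements still fix vertices.
A connected graph is \emph{$2$-connected} if it has at least two edges and any two of them lie on an embedded circle.

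\begin{prop}\label{p:links}
Let $X$ be taut.
\begin{enumerate}
\item Every link component has non-trivial stabilizer, and is either a line or $2$-connected.
\item If $v$ has only one link component, and this component is a line, then $Z_v$ contains a non-trivial pinned element.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $\Lambda$ be a link component at $v$.
Let $\Lambda_0\subset\Lambda$ be a finite connected subgraph whose translates share no corner.
Suppose that it meets the rest of $\Lambda$ in a set $\partial\Lambda_0$ of vertices lying in a single orbit.
We modify $X$ equivariantly.
Create a vertex $v_0$ with trivial stabilizer and an edge $vv_0$, and move the corners of $\Lambda_0$ to $v_0$.
Each $e\in\partial\Lambda_0$ gets a copy $e_0$ ending at $v_0$, and we add a triangle bounded by $e$, $e_0$ and $vv_0$.
This preserves the homotopy type and adds $|\partial\Lambda_0|$ orbits of triangles.
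We may now begin a reduction by collapsing any edge at $v_0$.

If $Z_\Lambda$ is trivial, take $\Lambda_0=\Lambda$.
No triangle is added and one is lost, a contradiction.

Suppose that $\Lambda$ is not $2$-connected, and consider its tree of blocks and cut vertices.
The group $Z_\Lambda$ acts on this tree cocompactly, with trivial edge stabilizers.
If the tree has a leaf, take for $\Lambda_0$ the corresponding block, which is finite.
We add one triangle, and collapsing $e_0$ destroys it together with an old one.
This is again a contradiction.
In particular, no edge of $X$ lies in exactly one triangle.

So the tree has no leaf.
Since $Z_\Lambda$ is abelian, the tree is a line and $Z_\Lambda=\langle z\rangle$ translates along it.
Suppose that $\Lambda$ is not a line.
Then there is a cut vertex $e$ which has degree at least two in the part $\Lambda_0$ of $\Lambda$ between $e$ and $ze$.
We add two triangles, and claim that collapsing $e_0$ destroys at least three orbits.

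It destroys one new triangle, and the old triangles carrying two corners at $e_0$.
If these lie in distinct orbits we are done.
Otherwise a non-symmetric triangle $t$ has two sides in the orbit of $e_0$.
Its third side is not in this orbit.
Indeed, we would then have $e_0=[v_0,gv_0]$ and $t=(v_0,gv_0,g^2v_0)$ with $g^3=1$, so $t$ would be symmetric.
The third side becomes a loop and is collapsed too.
This destroys another orbit of triangles, which proves the claim and gives a contradiction.

(2) Here $Z_v=\langle z\rangle$.
In the presentation of $G(X)$ we can normalize the corners at $v$ so that all carry the trivial label, except one which carries $z$.
Replace the product of $z$ with an adjacent edge by a new edge.
This eliminates $z$ and makes the group of $v$ trivial, so that reduction destroys a triangle.
Tautness allows this only if $Z_v$ contains a non-trivial pinned element.
\end{proof}

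It follows that the stabilizer of a piece of a taut complex is non-abelian, since it contains the groups $Z_\Lambda$ at both ends of an edge.
A piece is \emph{smooth} if each of its edges lies in exactly two triangles, and \emph{rigid} otherwise.

\begin{prop}\label{p:taut}
Let $X$ be taut and $S$ an abelian splitting of $L$.
Assume that no non-trivial pinned element fixes a moving vertex.
\begin{enumerate}
\item The stabilizer of each rigid piece is elliptic in $S$.
\item If $v$ is moving, then $Z_v$ is infinite cyclic and $v$ has exactly two link components. They are lines in smooth pieces.
\item Assume that $X$ has no free edge.
Then each vertex of $X_S$ either has at most two link components, or comes from a single non-moving vertex of $X$ and has no more link components than it.
\end{enumerate}
\end{prop}

\begin{proof}
The complex $X_S$ has the same complexity as $X$, and is taut.

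(1) Call a link component \emph{singular} if it has a vertex of degree at least three.
It is $2$-connected, so all its triangles have the same centre by Lemma~\ref{l:resolve}.
A corner is singular if its link component is.
We claim that no triangle has exactly one singular corner.

Mark the midpoint of every edge of $\tilde X$ with exactly one singular end, and join the marked points in pairs inside the triangles.
Marked edges lie in exactly two triangles.
We therefore get disjoint curves with cyclic stabilizers.
Resolve their dual tree, attaching each leaf $\xi_\Lambda$ at the region which contains the vertex of $\Lambda$.
Let $\Lambda$ be singular at $v$.
A triangle of $\Lambda$ is centred at the region of $v$ if and only if it has a second singular corner.
Some triangle of $\Lambda$ does, because both ends of an edge lying in three triangles are singular.
By Lemma~\ref{l:resolve}, applied to this dual tree, they all do.
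This proves the claim.

Hence every side of a triangle with a singular corner has a singular end.
The adjacent triangles again have a singular corner, and have the same centre in $S$.
So all the triangles of a rigid piece have one centre, which is fixed by the stabilizer of the piece.

(2) Let $\Lambda$ be a link component at $v$ whose stabilizer is not elliptic.
By (1) it lies in a smooth piece, so it is a line $(e_i)_{i\in\Z}$.
Orient $\ell_v$ toward $\xi_\Lambda$, and let $p_i$ be the point where $\ell_{e_i}$ leaves $\ell_v$.
We number the edges so that $p_i\to-\infty$ as $i\to-\infty$.
Choose $i$ with $p_i>p_m$ for all $m<i$, and let $\theta$ be the turn of $\ell_v$ at $p_i$.
It is identified with a turn of $\ell_{e_m}$ for every $m<i$.
The last of these is a side of the triangle between $e_{i-1}$ and $e_i$.
So $\theta$ is a side of a triangle of $X_S$, and has trivial stabilizer.

Therefore $Z_v$ acts freely on $\ell_v$ and is infinite cyclic.
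No group $Z_\Lambda$ at $v$ is elliptic, so all link components at $v$ are lines in smooth pieces.
There are at least two of them by Proposition~\ref{p:links}(2).
This holds at every moving vertex.
Suppose that $v$ has at least three.

Consider the turns over $\theta$ of the lines $\ell_e$, for $e$ in a smooth piece of $X$.
Each of the two triangles containing $e$ either has this turn as a side, or identifies it with a turn of another edge.
These turns thus form paths.
If the axis of a moving vertex $w$ contains $\theta$, each link component at $w$ supplies a ray in these paths.
We add $w$ as a node at the end of these rays.
Let $\sigma$ be the component containing $v$.

All the turns in $\sigma$ give the same edge of $X_S$, so no two are in the same orbit.
There are finitely many orbits of turns outside the glued subrays, and finitely many on axes.
Hence $\sigma$ is homeomorphic to a finite graph.
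Its nodes have degree at least two, and its leaves are triangles having $\theta$ as a side.

Suppose that $\sigma$ is a tree.
It has at least three leaves, so the links at the ends of $\theta$ are $2$-connected.
By Lemma~\ref{l:resolve}(2), the three triangles already shared an edge in $X$.
This is impossible in a smooth piece.

So $\sigma$ contains a circle.
Among the triangles through which it passes, choose one whose centre $y$ is nearest to $p_i$.
Consecutive lines along the circle agree up to the centre of the triangle between them, and the lines along a ray converge to an axis.
Hence all lines and axes along the circle contain $[p_i,y]$.
As in the proof of Lemma~\ref{l:resolve}, the triangles centred at $y$ give a cycle in a link of $X_S$.
By Lemma~\ref{l:resolve}(2) it comes from a circular link component of $X$.
But then the turns over $\theta$ along this component form a closed path, which is all of $\sigma$ and does not contain $v$.
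This is a contradiction.

(3) Work before the reduction.
A class of crossings over an edge of $S$ is connected and has two sides.
Since the subrays are far out, the turns on either side are connected to each other through corners.
So the link of this class has at most two components, counting isolated points.
In the same way, each link component at a non-moving vertex gives one component.

Hence the free edges form paths, and collapsing them does not increase these counts unless a path joins two vertices of $X$.
This does not happen.
The path leaving a non-moving vertex along a link component follows the common part of the legs at that component, and stops at the first centre.
\end{proof}

\section{Shortening argument}\label{s:short}

\begin{defi}
A \emph{decomposition} of a finitely presented group $G$ presents it as the fundamental group of a finite bipartite graph of finitely generated groups.
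The edge groups are abelian, and the edge morphisms need not be injective.
The two classes of vertices are as follows.
\begin{itemize}
\item At an \emph{abelian} vertex $v$, the incident edge groups generate an abelian group $C_v$.
The vertex group is $C_v$, or $C_v\times\langle t_v\rangle$ with $t_v$ of infinite order.
\item A \emph{main} vertex is either \emph{rigid}, with no further condition, or a \emph{surface} vertex.
The group of a surface vertex is the fundamental group of a compact orientable surface of negative Euler characteristic, and its edges are the boundary components.
\end{itemize}
\end{defi}

Let $\Mod$ be the group of automorphisms of $G$ generated by the Dehn twists by elements of edge groups, and by the homeomorphisms of the surfaces fixing the boundary.
Cutting the surfaces into pairs of pants refines the decomposition.
Up to $\Mod$ there are finitely many such refinements $\mathcal D_1,\dots,\mathcal D_m$.
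For each main vertex $w$ of each $\mathcal D_i$, fix a finite generating set $U_w$ containing generators of the incident edge groups.

Let $H$ act on $M$ as in (I) or (II) of Section~\ref{s:trees}.
For $\psi\colon G\to H$ we set
\[
\mu(\psi)=\min_i\ \max_{w\in\mathcal D_i}\ \lambda^+(\psi(U_w)).
\]
We call $\psi$ \emph{non-degenerate} if, in every $\mathcal D_i$, edge groups have non-trivial image and main vertex groups have non-abelian image.
A \emph{move} consists in precomposing $\psi$ with an element of $\Mod$, or in replacing some $\psi(t_v)$ by a root of it which commutes with $\psi(C_v)$.
Below, implicit constants depend only on $\delta$ and on the decomposition.

\begin{lemm}\label{l:twist}
If $\psi$ is non-degenerate, then moves transform it into a morphism of energy $O(\mu(\psi)+1)$.
\end{lemm}

\begin{proof}
Let $g,h$ be commuting non-trivial elements of $H$.
Let $x,y\in M^+$ satisfy $|gx-x|\leq d$ and $|hy-y|\leq d$, with $d\geq1$.
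We claim that $|h^my-x|=O(d)$ for some $m$.
We also claim that every element of the centralizer of $g$ is a power of an element of this centralizer moving $x$ by $O(d)$.
We use (A1).

If $g$ is elusive, the set of points that it moves by at most $d$ has diameter $O(d)$ and is invariant under the centralizer.
So the centralizer, and in particular $h$, moves $x$ by $O(d)$.
Applying the same bound to $h$ gives $|x-y|=O(d)$.

If $g$ is loxodromic, then $x$ and $y$ lie within $O(d)$ of the common axis.
Both $h$ and a generator of the centralizer translate along it by $O(d)$, and the claims follow.

If $g$ is conical, then $x$ and $y$ lie within $O(d)$ of points $x'$ and $y'$ at distance $\rho-\delta$ from the cone point.
For some $m$, the angle between $h^my'$ and $x'$ is at most the rotation angle of $h$.
The law of cosines gives $|h^my'-x'|\leq|hy'-y'|+2\delta=O(d)$.
Likewise the rotation of smallest angle, which generates the centralizer, moves $x'$ by at most $|gx'-x'|+2\delta$.
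This proves the claims.

Now take $\mathcal D_i$ realizing $\mu(\psi)$, and set $d=\mu(\psi)+1$.
View $\psi$ as a representation of the fundamental groupoid of $\mathcal D_i$.
For each main vertex $w$, choose a point of $M^+$ moved at most $d$ by $\psi(U_w)$.
At an abelian vertex $v$, each incident edge $e$ transports one of these points to a point $y_e$.
The generators of the edge group move $y_e$ by at most $d$, and one of them has a non-trivial image $h_e$.
A Dehn twist along $e$ replaces $y_e$ by $h_e^my_e$ and has no effect at the other edges.

By the claims, we can arrange that the points $y_e$ at each $v$ are $O(d)$-close to each other, and that $t_v$ moves them by $O(d)$.
The generators of $G$ are words of bounded length in the groupoid, so the energy is now $O(d)$.
\end{proof}

\begin{lemm}\label{l:pants}
Let $G$ act on an $\R$-tree $Y$ so that rigid vertex groups and edge groups are elliptic.
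For every $\epsilon>0$ there are $\alpha\in\Mod$ and $i$ such that $\lambda(\alpha(U_w))\leq\epsilon$ for all main vertices $w$ of $\mathcal D_i$.
\end{lemm}

\begin{proof}
If two isometries of a tree and their product have small translation lengths, then the pair has small energy.
So it suffices to find, on each surface $\Sigma$, a pants decomposition whose curves have small translation length.
If $\Sigma$ is closed, we first remove a point.

Take an ideal triangulation of the interior of $\Sigma$, and map the cusps of the universal cover equivariantly to $Y$.
The resulting edge lengths satisfy the triangle inequalities.
After discarding peripheral leaves, they define a compactly supported measured lamination $\nu$.
The translation length of any closed curve $\gamma$ is at most the intersection number $i(\gamma,\nu)$; see \cite{MO}.

There are finite area hyperbolic metrics in which $\nu$ is arbitrarily short, for instance along the Teichm\"uller ray which contracts $\nu$.
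By Bers' theorem, each has a pants decomposition of uniformly bounded length.
Its curves $\gamma$ have collars of definite width \cite{Bu}.
Thus $i(\gamma,\nu)$ is at most a constant times the length of $\nu$.
\end{proof}

\begin{prop}\label{p:short}
Let $H_k$ be as in (I) or (II).
Let $\mathcal M_k$ be a non-empty set of non-degenerate morphisms $G\to H_k$, closed under moves.
Assume that for every sequence $\psi_k\in\mathcal M_k$, the rigid vertex groups and the edge groups are elliptic in all abelian splittings of the limit group.

Then there is a sequence $\psi_k\in\mathcal M_k$ whose energy is bounded \oas.
In case (II) there is also one with $\mu(\psi_k)=0$ \oas.
\end{prop}

\begin{proof}
Let $\mu_k$ be the infimum of $\mu$ on $\mathcal M_k$.
By Lemma~\ref{l:twist} we can choose $\psi_k\in\mathcal M_k$ with $\lambda(\psi_k)=O(\mu_k+1)$.
Let $L$ be the limit group, which is non-abelian.

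Suppose that $L$ acts on a simplicial tree with trivial edge stabilizers.
By Lemma~\ref{l:pants}, all main vertex groups of some refinement are elliptic.
Edge groups are non-trivial in $L$, so all vertex groups have the same fixed point, which is fixed by $L$.
Thus $L$ is freely indecomposable.

Suppose that $\mu_k$ tends to infinity along $\omega$.
By (A2), so does $\lambda(\psi_k)$.
Proposition~\ref{p:limit} shows that Lemma~\ref{l:pants} applies to the limit tree.
With (A2) again, for each $\epsilon>0$ we get $\alpha\in\Mod$ such that $\mu(\psi_k\circ\alpha)\leq\epsilon\lambda(\psi_k)$ \oas.
For small $\epsilon$ this is less than $\mu_k$, a contradiction.
So $\mu_k$ and $\lambda(\psi_k)$ are bounded.

In case (II), the ultralimit of the trees without rescaling is then an abelian splitting of $L$.
Lemma~\ref{l:pants} with $\epsilon<1$ gives $\alpha$ with $\mu(\psi_k\circ\alpha)=0$ \oas.
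\end{proof}

\section{Lifting theorem for finitely presented groups}\label{s:lift}

\begin{theo}\label{t:fp}
For every finitely presented group $G$ there are $s$ and $N$ such that, for every odd $n\geq N$, every morphism $G\to\Gamma/\Gamma^n$ is $s$-liftable.
\end{theo}

\begin{proof}
Otherwise there are odd integers $n_k$ tending to infinity and morphisms $G\to\Gamma/\Gamma^{n_k}$ which are not $k$-liftable.
Each factors through an approximation group.

Consider any sequence of morphisms from a finitely presented group to approximation groups of $\Gamma/\Gamma^{n_k}$.
Call it \emph{bad} if there is no $s$ for which the induced morphisms to $\Gamma/\Gamma^{n_k}$ are $s$-liftable \oas.
A \emph{bad complex} is a reduced $L$-complex $X$, where $L$ is a subgroup of an ultraproduct of such approximation groups, and $G(X)\to L$ is represented by a bad sequence.
Developing a triangular presentation over the limit group of a bad sequence gives a bad complex.

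\medskip\noindent\textbf{Step 1. A minimal complex.}
Let $X$ be a bad complex of minimal complexity.
Any such complex is taut, with no pinned element.
If $X$ has free edges, then $G(X)$ is the free product of a free group and of the groups of the components left after removing them.
One of these components is bad by Lemma~\ref{l:liftable}(2), and its complexity is not larger.
So we may assume that $X$ has no free edge.
It has a triangle by Lemma~\ref{l:liftable}(3).
Let $\psi_k\colon G(X)\to\Gamma_{j_k}$ be the bad sequence, and $\phi_k$ the induced morphisms to $\Gamma/\Gamma^{n_k}$.

\medskip\noindent\textbf{Step 2. Removing the roots.}
Let $C_v\subset Z_v$ be generated by the stabilizers of the link components at $v$.
In the graph of groups of the incidence tree, replace each $Z_v$ by $C_v$, and let $G^-$ be the resulting subgroup of $G(X)$.
We recover $G(X)$ by amalgamating the groups $Z_v$ along the groups $C_v$.

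Call $v$ \emph{marked} if $\phi_k(Z_v)\neq\phi_k(C_v)$ \oas.
Let $G^+$ be obtained from $G^-$ by amalgamating $C_v\times\langle t_v\rangle$ at each marked vertex.
It has a triangular presentation with the same triangles and link components as that of $G(X)$.
We consider morphisms $\psi\colon G^+\to\Gamma_j$, with $j\leq j_k$, such that
\begin{itemize}
\item[$(*)$] $\psi$ lifts $\psi_k$ on $G^-$, and for each marked $v$ the image of $t_v$ in $\Gamma/\Gamma^{n_k}$ generates a subgroup containing $\phi_k(Z_v)$.
\end{itemize}
They exist, because $\phi_k(Z_v)$ is cyclic.
Any sequence of them is bad.
To see this, apply Lemma~\ref{l:liftable}(1) to $C_v\subset Z_v$ at unmarked vertices, and to $C_v\times\langle t_v\rangle\subset Z_v\times\langle t_v\rangle$ at marked ones.

\medskip\noindent\textbf{Step 3. A decomposition of $G^+$.}
The quotient of a smooth piece becomes a punctured surface once we remove the vertices and the centres of the symmetric triangles.
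We regard each such centre as an abelian vertex with group $\Z/3\Z$.

Call $v$ \emph{regular} if it is unmarked and has exactly two incident edges in the graph of groups, both leading to smooth pieces and both with group $C_v\cong\Z$.
Glue the surfaces along the regular vertices.
Each resulting component $\Sigma$ accounts for exactly $-2\chi(\Sigma)$ orbits of triangles.
Now cut $\Sigma$ along an essential multicurve and triangulate the parts ideally.
This gives another triangular presentation of $G^+$ with $T(X)$ relators, in which the curves are vertices.

Suppose that $\Sigma$ is not orientable, and cut off a M\"obius band.
Then $G^+$ is obtained from a group $G'$ by adjoining a square root to the new boundary curve $z$.
Since $n_k$ is odd, the restrictions to $G'$ form a bad sequence, by Lemma~\ref{l:liftable}(1).
The group $G'$ has a triangular presentation with $T(X)$ relators, in which the vertex $\langle z\rangle$ is a single puncture.
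Eliminating $z$ as in Proposition~\ref{p:links}(2) gives a bad complex with fewer triangles, a contradiction.

So the surfaces are orientable.
Together with the rigid pieces and the non-regular vertices, they form a decomposition of $G^+$.

\medskip\noindent\textbf{Step 4. Shortening.}
For each $k$, take the least $j$ for which some $\psi\colon G^+\to\Gamma_j$ satisfies $(*)$.
Let $\mathcal M_k$ be the set of all $\psi\circ\alpha$, for such $\psi$ and for $\alpha\in\Mod$.
It is closed under moves.
Consider any sequence in the sets $\mathcal M_k$, and let $L'$ be its limit group.
This sequence is bad.

Develop the presentation of Step~2 over $L'$, to get a bad complex $X'$.
At a non-regular vertex, $C_v$ embeds in $L'$, because $\Mod$ acts on it by conjugation.
At a regular vertex the link components had no cycle.
So, unless $T$ or $F$ drops, every cycle of $X$ gives a cycle of $X'$.
Hence $c(X')\leq c(X)$.
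By minimality there is equality, and $X'$ is taut.

The presentations of Step~3 also develop to bad complexes, so they lose no triangle.
Therefore no curve of a pants decomposition dies in $L'$, and no pair of pants or rigid piece has abelian image.
The sequence was arbitrary, so all elements of $\mathcal M_k$ are non-degenerate \oas.

Let $S$ be an abelian splitting of $L'$.
Rigid pieces are elliptic by Proposition~\ref{p:taut}(1).
Let $v$ be a moving vertex.
By Proposition~\ref{p:taut}(2), it has exactly two link components, so $C_v$ has index at most two in its stabilizer.
If $v$ were marked, we would have $t_v^2\in C_v$ in $L'$.
As $n_k$ is odd, $(*)$ would give $\phi_k(Z_v)=\phi_k(C_v)$ \oas, a contradiction.
So $v$ is unmarked, its stabilizer preserves both components, and $v$ is regular.
Consequently all edge groups of the decomposition are elliptic in $S$.

By Proposition~\ref{p:short}, the sets $\mathcal M_k$ contain morphisms of bounded energy.
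If $j\geq1$ \oas, these lift to $\Gamma_{j-1}$ by (A3), contrary to the choice of $j$.
So $j=0$ \oas.
But a sequence of morphisms to $\Gamma$ is not bad.
\end{proof}

\section{Accessibility}\label{s:access}

Let $A_0\supset A_1\supset\cdots$ be finitely generated, non-abelian, freely indecomposable CSA groups.
Assume that each $A_j=A_{j+1}*_{C_j}B_j$ is a root splitting with $B_j$ infinite cyclic, and let $S_j$ be its tree.
By the description of fixed points in Section~\ref{s:prelim}, two subgroups of $A_{j+1}$ which are conjugate in $A_j$ are conjugate in $A_{j+1}$.

A subgroup of $A_j$ is \emph{stable} if it is conjugate into $A_i$ for all $i>j$.
An infinite cyclic subgroup of $A_j$ is \emph{transient} if, for some $i\geq j$, one of its elements is conjugate to an element of $A_i$ which is hyperbolic in $S_i$.
A transient subgroup has no non-trivial stable subgroup.
This section proves the following result.

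\begin{theo}\label{t:access}
Only finitely many of the groups $B_j$ are transient.
\end{theo}

\subsection{Generating the floor}

Let $L=A*_CB$ be a root splitting with $B$ infinite cyclic.
A \emph{labelled graph} is a finite connected bipartite graph with subgroups $A_x\subset A$ and $B_y\subset B$ at its two kinds of vertices, and a label $(a_e,b_e)\in A\times B$ on each edge.
An edge reads $a_eb_e$ from $x$ to $y$.
The graph \emph{represents} the subgroup of elements read along loops at a base vertex of type $A$, where one may insert elements of the vertex groups on the way.

\begin{lemm}\label{l:fold}
Suppose that a labelled graph represents $L$.
There are elements $c_e\in C$ such that, after replacing each $b_e$ by $c_e$ and each $B_y$ by $B_y\cap C$, the graph represents $A$.
\end{lemm}

\begin{proof}
We use induction on the number of edges.
The following operations affect neither the hypothesis nor the conclusion:
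\begin{itemize}
\item multiplying $a_e$ by an element of $A_x$, or $b_e$ by an element of $B_y$;
\item replacing $(a_e,b_e)$ by $(a_ec,c^{-1}b_e)$, for $c\in C$;
\item multiplying all labels at a vertex by one element of $A$ or $B$, and conjugating its group accordingly;
\item for $c\in C$, adding $c$ to $B_y$ if $a_eca_e^{-1}\in A_x$, or adding $a_eca_e^{-1}$ to $A_x$ if $c\in B_y$.
\end{itemize}
So we may assume that $a_e^{-1}A_xa_e\cap C=B_y\cap C$ for every edge.

Suppose that two edges $e\neq e'$ share a vertex $x$ and satisfy $a_{e'}\in A_xa_eC$, or share a vertex $y$ and satisfy $b_{e'}\in Cb_eB_y$.
We make these two labels equal and fold the edges.
The induction hypothesis gives elements $c$ for the folded graph.

If the other ends of $e$ and $e'$ are distinct, the fold makes the remaining labels equal and merges the two vertex groups.
We set $c_{e'}=c_e$.
This works because $\langle B_y,B_{y'}\rangle\cap C=\langle B_y\cap C,B_{y'}\cap C\rangle$ in a cyclic group.

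If the other ends coincide, the fold adds one generator to the group of that vertex.
If the vertex has type $A$, we again set $c_{e'}=c_e$.
If it has type $B$, we choose $c_{e'}$ so that $c_e^{-1}c_{e'}$ generates the intersection of the new vertex group with $C$.

If no fold is possible, the Bass--Serre tree of the graph embeds in that of $L$.
The graph is then a single edge with vertex groups $A$ and $B$, and the result is clear.
\end{proof}

\subsection{A relative Betti number}

Let $\U\supset\ell^2(A_0)$ be the algebra of operators affiliated with the von Neumann algebra of $A_0$.
We use the following standard facts; see \cite[Chapter~8]{Lu} and \cite{PT}.
The dimension of $\U$-modules is additive, and is positive on non-zero submodules of $\U^m$.
The rank of a matrix over a group ring does not change when the group is enlarged.
The vectors fixed by a subgroup $H$ form a module of dimension $1/|H|$, which is zero if $H$ is infinite.
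Finally $H^1(Z,\U)=0$ if $Z\subset A_0$ is finitely generated and abelian.

A \emph{datum at level $j$} consists of a finitely presented group $G$, an epimorphism $G\onto A_j$, and a finite family $\mathcal H$ of finitely generated subgroups of $G$ with stable image.
A cocycle $G\to\U$ is \emph{admissible} if its restriction to each member of $\mathcal H$ is a coboundary.
We set
\[
\beta(G,\mathcal H)=\dim\{\text{admissible cocycles}\}-1.
\]
This number does not increase if we enlarge $\mathcal H$ or pass to an intermediate quotient.

The definition makes sense for any morphism to $A_0$.
Suppose that $G$ is a finite graph of groups in which the members of $\mathcal H$ are assigned to vertex groups.
Suppose that each edge group is trivial, or is infinite cyclic and embeds in $A_0$.
Cocycles on edge groups are coboundaries, so the Mayer--Vietoris sequence gives
\begin{equation}\label{e:add}
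\beta(G,\mathcal H)=\sum_v\beta(G_v,\mathcal H_v)+\#\{\text{edges with trivial group}\}.
\end{equation}

A \emph{model} is a reduced $A_j$-complex $X$ with a datum $(G(X),\mathcal H)$ satisfying one more condition.
Each member of $\mathcal H$ has a finite generating set such that $h$, $hh'$ and $[h,h']$ fix vertices of $\tilde X$, for all generators $h,h'$.
These are the pinned elements.
Every datum has a quotient which is a model.
A moving vertex for $S_j$ has transient stabilizer, so no non-trivial pinned element fixes it.

\begin{lemm}\label{l:floor}
Let $X$ be a taut model at level $j$ whose pieces are elliptic in $S_j$.
Replace each vertex group contained in a conjugate of $B_j$ by its intersection with the corresponding conjugate of $C_j$.
The resulting presentation develops to a model at level $j+1$, through a morphism which is conjugate to the old one on each piece and each vertex group.
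Neither the complexity nor $\beta$ increases.
\end{lemm}

\begin{proof}
Consider the graph of groups of the incidence tree.
Each piece fixes a vertex of type $A$ in $S_j$.
If $v$ has a link component, then $Z_v$ contains a non-trivial elliptic element, so it is elliptic.
Any non-elliptic $Z_v$ is thus an infinite cyclic free factor, which we replace by a loop.

Map the tree equivariantly to $S_j$, sending $v$ to a vertex of type $B$ whenever $Z_v$ fixes one.
Subdivide the edges with trivial group, and collapse the edges mapped to points.
We get a graph of groups for $G(X)$ whose image is a labelled graph representing $A_j$.
Its groups of type $B$ are trivial or are the groups $Z_v$ of the statement.
Its edge groups embed in conjugates of $C_j$.

The new labels given by Lemma~\ref{l:fold} still respect the edge relations.
They define an epimorphism onto $A_{j+1}$ from the modified graph of groups.
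The triangles and link components of the presentation are unchanged, so the complexity does not increase.

Pinned elements are stable, so they lie in the modified vertex groups.
By Serre's lemma, the members of $\mathcal H$ are elliptic in the graph of groups, and they lie in the modified one for the same reason.
Equation~\eqref{e:add} gives the same value of $\beta$ before and after the modification.
\end{proof}

Start from any model.
We allow two operations: passing to a dominated model, and applying Lemma~\ref{l:floor}.
Among the models that can be reached, one of minimal complexity is called \emph{terminal}.
It is taut.
By Lemma~\ref{l:resolve}(3), we can continue from it forever, alternately resolving $S_j$ and applying Lemma~\ref{l:floor}.
All these \emph{descendants} are terminal.

\subsection{Terminal models}

Let $(X,\mathcal H)$ be a terminal model at level $j$.
A piece is \emph{stable} if its stabilizer is.
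Rigid pieces are stable, because they remain rigid, hence elliptic, in all descendants.
So any other piece is smooth.
Its stabilizer is non-abelian and, up to conjugacy, acts without fixed point on some $S_i$.
Therefore this stabilizer contains a non-abelian free group.

A \emph{cluster} is a connected component of the union of the stable pieces.
A \emph{subcluster} is defined in the same way, except that pieces are joined only at vertices whose stabilizer has torsion.
Non-trivial elements of such a stabilizer fix no edge in the trees $S_i$.
So the pieces of a subcluster have a common fixed point at each level, and the stabilizer of a subcluster is stable.
Let $\mathcal H^+$ consist of the stabilizers in $G(X)$ of representatives of the subclusters of $\tilde X$.
Let $\bar X$ be obtained from $X$ by collapsing each cluster to a vertex.

Let $a$ be an $\ell^2$ $2$-chain on $\bar X$.
If an edge $e$ separates the triangles $t$ and $t'$, then $|\partial a(e)|\geq\big||a(t)|-|a(t')|\big|$.
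The dual graph of each piece of $\bar X$ is non-amenable, and there are finitely many orbits of pieces.
Hence there is $\epsilon>0$ such that
\begin{equation}\label{e:gap}
\|\partial a\|\geq\epsilon\|a\|\qquad\text{for all }a.
\end{equation}

Let $\mathcal W$ be the set of numbers $r-\sum_{i=1}^m1/q_i$, with integers $r\geq0$, $0\leq m\leq2r+1$ and $q_i\geq3$.
Such a number is at least $(r-1)/3$.
For fixed $m$, there is no infinite increasing sequence of sums of $m$ unit fractions.
So $\mathcal W$ is well ordered.

\begin{lemm}\label{l:value}
We have $\beta(G(X),\mathcal H^+)\leq\beta(G(X),\mathcal H)$ and $\beta(G(X),\mathcal H^+)\in\mathcal W$.
\end{lemm}

\begin{proof}
By Serre's lemma, each $H\in\mathcal H$ fixes a node of the incidence tree.
Suppose that it preserves a piece which is not stable.
The stabilizer of this piece in $G(X)$ is the fundamental group of a hyperbolic orbifold of finite area.
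Its non-trivial pinned elements are rotations or parabolic isometries.
The commutator of two such isometries with distinct fixed points is hyperbolic.
So the generators of $H$ have a common fixed point, and $H$ fixes a vertex of $\tilde X$.
Thus every $H$ lies in a group $Z_v$ or in a conjugate of a member of $\mathcal H^+$.
This gives the inequality.

Consider the affine action on $\U$ of a cocycle admissible for $\mathcal H^+$.
Each $Z_v$ has a fixed point.
Each subcluster has a unique one, as its stabilizer has infinite image.
Two subclusters meeting at a vertex with torsion-free stabilizer have the same fixed point, since the groups $Z_\Lambda$ there are infinite.
So every cluster has a fixed point.
It follows that admissible cocycles modulo coboundaries are computed by the complex of equivariant $\U$-valued cochains on $\bar X$.

This complex has no cohomology in degree zero.
By \eqref{e:gap}, its cohomology in degree two has dimension zero.
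Hence $\beta(G(X),\mathcal H^+)=r-\sum_{i=1}^m1/q_i$.
Here $r$ is the number of orbits of edges of $\bar X$ minus the number of orbits of non-symmetric triangles.
The $q_i$ are the orders of the finite stabilizers of vertices and of symmetric triangles.

A free edge contributes $1$ to $r$ and has two ends.
A piece contributes $r'\geq1$, where $-r'$ is the Euler characteristic of its quotient punctured at the vertices and at the centres of symmetric triangles.
This surface has at most $r'+2\leq2r'+1$ punctures.
Since $\bar X$ is connected, $m\leq2r+1$.
\end{proof}

Consequently $\beta$ attains a minimum $\beta_0$ over all data at all levels.
It is attained by a terminal model, and then by all its descendants.

\begin{lemm}\label{l:tree}
If the terminal model $X$ satisfies $\beta=\beta_0$, then the incidence graph of $\bar X$ is a tree and $X$ has no free edge.
\end{lemm}

\begin{proof}
We have $\beta(G(X),\mathcal H^+)=\beta_0$.
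Killing an element of $\pi_1X$ cannot lower this number.
So all admissible cocycles vanish on $\pi_1X$.
In particular, every closed $\ell^2$ $1$-cochain on $\bar X$ vanishes on every finite $1$-cycle $z$.

Thus $z$ lies in the closure of the boundaries of $\ell^2$-chains.
By \eqref{e:gap}, $z=\partial a$ for an $\ell^2$-chain $a$.
The function $|a|$ is locally constant away from the support of $z$, so $a$ has finite support.
Hence $H_1(\bar X,\R)=0$, and the incidence graph is a tree.

A free edge would give an edge of this tree with trivial stabilizer, with non-trivial vertex stabilizers on both sides.
Then $A_j$ would be freely decomposable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:access}]
Suppose that infinitely many $B_j$ are transient.
Follow the descendants of a terminal model with $\beta=\beta_0$.
They have no free edge.
Each vertex of the first model with transient stabilizer is moving at some level, and there are finitely many orbits of vertices.
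Lemma~\ref{l:floor} does not increase the number of link components at a vertex.
So by Proposition~\ref{p:taut}(3), from some level on, every vertex with transient stabilizer has at most two link components.

Take such a level $j$ with $B_j$ transient.
Let $X$ be the descendant obtained just after resolving $S_j$, so that its pieces and vertex groups are elliptic.
Non-trivial stable subgroups fix no edge of $S_j$, so clusters are elliptic too.

Map the incidence graph of $\bar X$ equivariantly to $S_j$.
A vertex whose stabilizer lies in a conjugate of $B_j$ goes to the corresponding vertex of type $B$.
Any other node goes to the unique fixed point of its stabilizer.
Edges go to edges or points, and the map is onto.
So there is a vertex $v$ with $1\neq Z_v\subset B_j$.

A finite index subgroup of $B_j$ is thus elliptic in the tree of Lemma~\ref{l:tree}, hence so is $B_j$.
The stabilizer of a node fixed by $B_j$ is elliptic in $S_j$, so it equals $B_j$.
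We may therefore assume that $Z_v=B_j$.

The groups $Z_\Lambda$ at $v$ fix vertices of type $A$, so they lie in $C_j$.
Since $v$ has at most two link components, it has exactly two.
They are swapped by $B_j$ and have stabilizer $C_j$.
Their pieces are not stable, so they are lines.
In the next descendant, $v$ has a single link component, which is a line.
Its stabilizer is transient and contains no non-trivial pinned element.
This contradicts Proposition~\ref{p:links}(2).
\end{proof}

\section{Equations in root towers}\label{s:towers}

\begin{theo}\label{t:towers}
Let $F$ be a finitely generated free group and $G=F/R$ a quotient.
There is a finite set $W\subset R$ such that every morphism from $F$ to any root tower over $\Gamma$ which kills $W$ factors through $G$.
\end{theo}

\subsection{A minimal counterexample}

Let $(P_k)$ be a sequence of root towers over $\Gamma$.
A subgroup of $\prod_\omega P_k$ is \emph{tame} if it has two properties:
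its abelian subgroups are finitely generated, and the inclusion of each finitely generated subgroup $H$ is represented by morphisms $H\to P_k$.
Tameness passes to subgroups and conjugates.
By Sela \cite{Se09}, $\Gamma$ is equationally noetherian and abelian subgroups of its limit groups are finitely generated.
So finitely generated subgroups of $\prod_\omega\Gamma$ are tame.

We use the following criterion repeatedly.
\begin{itemize}
\item[$(\dagger)$] Let $L$ be a finitely generated subgroup with an acylindrical splitting over finitely generated abelian groups.
If each vertex group is tame or abelian, then $L$ is tame.
\end{itemize}
Indeed, the vertex groups are finitely generated, $L$ is finitely presented relative to them, and non-elliptic abelian subgroups are cyclic.

A finitely generated group is \emph{wild} if it has a non-tame embedding in an ultraproduct of root towers.
It is \emph{minimal wild} if moreover no proper quotient of it is wild.

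\begin{lemm}\label{l:minimal}
If Theorem~\ref{t:towers} fails, there is a minimal wild group.
\end{lemm}

\begin{proof}
There are morphisms $F\to P_k$ which kill an exhaustion of $R$ and do not factor through $G$.
Their limit group is a quotient of $G$, so it is wild.

By Zorn's lemma, it suffices to consider a strictly increasing sequence $(R_k)$ of normal subgroups with $F/R_k$ wild, and to show that $F/\bigcup R_k$ is wild.
Choose $w_k\in R_{k+1}\setminus R_k$.
There is a morphism from $F$ to a root tower which does not kill $w_k$, and whose kernel agrees with $R_k$ on the ball of radius $k$.
These morphisms have limit group $F/\bigcup R_k$, and none factors through it.
\end{proof}

\begin{lemm}\label{l:wild}
A minimal wild group $L$ is non-abelian and freely indecomposable.
Let $L=A*_CB$ be a non-trivial amalgam with $B$ abelian.
Then $[B:C]$ is finite and $A$ is minimal wild.
If $C$ is infinite cyclic, so is $B$.
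\end{lemm}

\begin{proof}
Fix a non-tame embedding of $L$.
Finitely generated abelian groups are tame, and proper retracts of $L$ are tame by minimality.
So $(\dagger)$ gives the first assertion.
It also shows that $C$ is never a direct factor of $B$, since $A$ would be a retract.
The group $B/C$ is finitely generated.
If it were infinite, we could enlarge $A$ and $C$ so that $B/C\cong\Z$, and $C$ would be a direct factor.

To see that $A$ is minimal wild, we may assume that $B=\langle C,b\rangle$ with $[B:C]=p$ prime.
The group $A$ is a retract of the kernel of $L\onto B/C$, so it is finitely generated.
It is wild by $(\dagger)$.
Let $A'\subset\prod_\omega P_k$ be a proper quotient of $A$.
The image of $C$ lies in $\prod_\omega Z_k$, with $Z_k$ maximal abelian in $P_k$.
Let $(c_k)$ represent the image of $b^p$.
Adjoin a $p$-th root of $c_k$ to the abelian group $Z_k$, and divide by the $2$-primary torsion to get $Z_k'$.

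The map $A\to A'$ extends to a non-injective morphism from $L$ to the ultraproduct of the towers $P_k*_{Z_k}Z_k'$.
Its image is tame, hence so is $A'$.

Finally, suppose that $C$ is infinite cyclic and that $B$ contains an element $\tau$ of prime order.
Then $A*_C(C\times\langle\tau\rangle)$ is minimal wild by the above.
But $C$ is a direct factor of $C\times\langle\tau\rangle$, a contradiction.
\end{proof}

\subsection{JSJ decomposition}

Let $L$ be minimal wild.
Let $J$ be the tree of cylinders of its abelian JSJ decomposition; see \cite[Section~6]{CS} and \cite{GL}.
It is bipartite and $2$-acylindrical, with non-trivial edge groups.
The vertex groups of one class are maximal abelian.
The others are non-abelian.
Each of them is either \emph{rigid}, meaning elliptic in all abelian splittings, or the fundamental group of a hyperbolic orbifold with cone points of odd order.

In the orbifold case, the incident edge groups are all the boundary subgroups and possibly some cone point groups.
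Edge groups are elliptic in every abelian splitting of $L$.
Such a splitting induces on an orbifold group the splitting dual to a family, possibly empty, of disjoint simple closed geodesics.

A \emph{star} is a decomposition of $L$ with a central vertex group $A$ and abelian leaves $B_i$, attached along proper finite index subgroups $C_i$.
Its \emph{order} is $\prod[B_i:C_i]$.
The centre of a star is minimal wild, by Lemma~\ref{l:wild}.

\begin{lemm}\label{l:star}
The orders of the stars of $L$ are bounded.
\end{lemm}

\begin{proof}
Let $S$ be the tree of a star.
Refine $J$ along the induced geodesics, with a vertex for each annulus or M\"obius band around them.
The non-abelian vertex groups of the refinement are elliptic in $S$.
Its abelian vertex groups are maximal abelian, and are elliptic because they contain non-trivial elliptic elements.

As in the proof of Theorem~\ref{t:access}, the refinement maps onto $S$, with edges going to edges or points.
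So each $B_i$ is one of its vertex groups, and $C_i$ contains the subgroup generated by the incident edge groups.
The index of that subgroup is finite at a vertex of $J$, by Lemma~\ref{l:wild}.
It is one for an annulus and two for a M\"obius band.
The number of M\"obius bands is bounded, and the lemma follows.
\end{proof}

\begin{prop}\label{p:root}
A minimal wild group has a root splitting $A*_CB$ with $B$ infinite cyclic.
\end{prop}

\begin{proof}
We first show that $L$ has some root splitting.
Suppose not.
Then the orbifolds of $J$ are orientable, and its abelian vertex groups are generated by the incident edge groups.
Fix a non-tame embedding $L\subset\prod_\omega P_k$.

We build a finitely presented group $G\onto L$ with a decomposition as in Section~\ref{s:short}.
Remove the cone points from the orbifolds, and attach each new boundary component to an abelian vertex, creating a finite cyclic one if necessary.
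Replace the edge groups at rigid vertices by non-trivial finitely generated subgroups.
Replace each abelian vertex group by the subgroup which its new edge groups generate.
Replace each rigid group by a finitely presented group containing its new edge groups and mapping to it with non-abelian image.
If these groups are large enough, the map $G\to L$ is onto.

Let $\phi_k\colon G\to P_k$ represent this map.
Let $\mathcal N_k$ be the set of morphisms $G\to P_k$ which are conjugate to $\phi_k$ on each rigid and each abelian vertex group.
In a CSA group, two conjugations which agree on a non-trivial element agree on its centralizer.
So the limit of any sequence in the sets $\mathcal N_k$ factors through a morphism $\psi\colon L\to\prod_\omega P_k$, which is a conjugation on each rigid vertex group of $J$.

The image of $\psi$ is not tame.
Otherwise the rigid groups of $J$ would be tame.
The orbifold groups are tame in any case, so $L$ would be tame by $(\dagger)$.
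Hence $\psi$ is injective, and its image is not contained in $\prod_\omega\Gamma$.

Let $H_k$ be the lowest stage of the tower $P_k$ containing the image of some element of $\mathcal N_k$.
Let $\mathcal M_k$ be the set of elements of $\mathcal N_k$ with image in $H_k$.
We have just seen that $H_k\neq\Gamma$ \oas, so $H_k$ acts on the tree of its last root splitting.
Every limit $\psi$ is injective, so the hypotheses of Proposition~\ref{p:short} hold in case (II).
Thus \oas\ there is $\psi_k\in\mathcal M_k$ for which all main vertex groups of some $\mathcal D_i$ are elliptic.

These groups have non-abelian images, so they fix vertices of the type of the floor.
Consider the vertices fixed by the neighbours of an abelian vertex $v$ of $\mathcal D_i$.
Either they coincide, or they are adjacent to a vertex whose stabilizer is the centralizer of $\psi_k(C_v)$.
In the second case this centralizer acts transitively on the adjacent vertices.
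Twisting along the edges of $\mathcal D_i$ by elements of these centralizers makes all the fixed vertices coincide.
We get an element of $\mathcal N_k$ whose image is conjugate into the floor of $H_k$, a contradiction.

Now choose a star of $L$ with no infinite cyclic leaf and of maximal order, allowing the star with no leaf.
Its centre is minimal wild, so it has a root splitting $A*_CB$.
By Lemma~\ref{l:wild}, the edge groups of the star are not infinite cyclic, so they are elliptic in this splitting.
The two decompositions combine into a star of larger order.
By maximality, $B$ is an infinite cyclic leaf of it.
Collapsing the other edges gives the required splitting of $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:towers}]
Otherwise Lemma~\ref{l:minimal} gives a minimal wild group $A_0$.
Proposition~\ref{p:root} and Lemma~\ref{l:wild} then give minimal wild groups $A_j=A_{j+1}*_{C_j}B_j$ as in Section~\ref{s:access}.
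By Theorem~\ref{t:access}, there is $j$ such that no $B_i$ with $i\geq j$ is transient.
At each later step, the edge groups obtained since step $j$ are therefore elliptic.
By induction on $i$, the group $A_j$ has a star with centre $A_i$ and order at least $2^{i-j}$.
This contradicts Lemma~\ref{l:star}.
\end{proof}

\section{Applications}\label{s:appl}

\subsection{Finitely generated groups}

The next statement contains Theorems~\ref{i:tower} and~\ref{i:noeth}.

\begin{theo}\label{t:main}
Let $F$ be a finitely generated free group and $G=F/R$ a quotient.
There are a finite set $W\subset R$ and integers $s,N$ with the following property.
For every odd $n\geq N$, every morphism $F\to\Gamma/\Gamma^n$ killing $W$ factors through an $s$-liftable morphism $G\to\Gamma/\Gamma^n$.
\end{theo}

\begin{proof}
Take $W$ from Theorem~\ref{t:towers}, and apply Theorem~\ref{t:fp} to the quotient of $F$ by the normal closure of $W$.
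The resulting lift to a root tower kills $W$, so it factors through $G$.
\end{proof}

\begin{coro}\label{c:virtual}
Theorem~\ref{i:virtual} holds.
\end{coro}

\begin{proof}
Let $G_0$ be the intersection of the finitely many subgroups of $G$ of index at most $s$, and use Lemma~\ref{l:virtual}.
\end{proof}

\subsection{Groups with unique roots}

For a subring $D$ of $\Q$, the completion $\Gamma^D$ is a subgroup of $\Gamma^\Q$.
It is an increasing union of torsion-free hyperbolic root towers over $\Gamma$, and its maximal abelian subgroups are $D$-modules \cite{KM1,MR}.
If $n$ is coprime to $d$, then $d$-th roots exist and are unique in $\Gamma/\Gamma^n$.
In that case $\pi$ extends uniquely to $\Gamma^{\Z[1/d]}$.

\begin{coro}\label{c:roots}\
\begin{enumerate}
\item Every system of equations without coefficients, in finitely many unknowns, is equivalent in $\Gamma^\Q$ to a finite subsystem.
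\item For every finitely generated group $G$ there is an even integer $d$ such that
\[
\mathrm{Hom}\big(G,\Gamma^{\Z[1/d]}\big)\to\mathrm{Hom}\big(G,\Gamma/\Gamma^n\big)
\]
is onto for all large $n$ coprime to $d$.
\item An existential sentence which holds in $\Gamma^\Q$ holds in $\Gamma/\Gamma^p$ for all large primes $p$.
One which fails in $\Gamma^\Q$ fails in $\Gamma/\Gamma^p$ for all large primes $p$.
\end{enumerate}
\end{coro}

\begin{proof}
(1) Every finitely generated subgroup of $\Gamma^\Q$ lies in a root tower, so Theorem~\ref{t:towers} applies.

(2) Take $s$ from Theorem~\ref{t:main} and set $d=2\,s!$.
Let $P$ be a tower of size at most $s$.
The inclusion of $\Gamma$ extends, one stage at a time, to a morphism $P\to\Gamma^{\Z[1/d]}$, because the maximal abelian subgroups of the target are $\Z[1/d]$-modules.
By uniqueness of roots, this morphism commutes with the projections to $\Gamma/\Gamma^n$.

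(3) It suffices to treat a finite system of equations and inequations.
By (2), a solution in $\Gamma/\Gamma^p$ with $p$ large lifts to a solution of the equations in $\Gamma^\Q$.
The lift automatically satisfies the inequations.

Conversely, a solution in $\Gamma^\Q$ lies in a torsion-free hyperbolic root tower $P$.
If $p$ does not divide its size, then $P/P^p\cong\Gamma/\Gamma^p$ \cite[Section~5.3]{CS}.
Any finite set of non-trivial elements of $P$ survives in $P/P^p$ for large $p$; see \cite{Ol} or \cite[Section~3.2]{CS}.
\end{proof}

\end{document}
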